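\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,mathtools}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\Q}{\mathsf Q}
\newcommand{\sE}{\mathsf E}
\newcommand{\sB}{\mathsf B}
\newcommand{\sh}{\mathsf h}
\newcommand{\sj}{\mathsf j}
\newcommand{\sJ}{\mathsf J}
\newcommand{\sZ}{\mathscr Z}
\newcommand{\cF}{\mathcal F}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
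\newcommand{\fm}{\mathfrak m}
\newcommand{\one}{\mathbf 1}
\newcommand{\bl}{\blacktriangleleft}
\newcommand{\br}{\blacktriangleright}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Lip}{Lip}

\begin{document}

\title[Covering asymptotics and Hausdorff gauges for the SHF]{Exact covering asymptotics and Hausdorff gauges\\ for the critical 2D SHF}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The critical two-dimensional stochastic heat flow (SHF) is a singular random measure. Ganguly and Nam showed that its mass is carried by $\e^{-2}(\log\e^{-1})^{-1/2+o(1)}$ balls of radius $\e$. We determine such covering numbers up to a factor $1+o(1)$. Almost surely, the least number of balls that carry a fraction $q$ of the mass of the unit square is asymptotic to
\[
C_q\,\e^{-2}(t\log\e^{-1})^{-1/2}e^{\Phi^{-1}(q)\sqrt t},\qquad t=\log\log\e^{-1},
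\]
where $\Phi$ is the standard Gaussian distribution function. The constant $C_q$ is explicit in terms of the total mass, a renormalized entropy and the geometry of the hexagonal lattice. We also find the exact asymptotics of the mass captured or missed when the logarithmic exponent differs from $1/2$, and of the area of the level sets at every logarithmic height. Finally, at a point sampled from the SHF, the logarithm of the local density is a Brownian motion with drift in the time $t$, up to a convergent error. Hence the SHF has no exact Hausdorff gauge, and Kolmogorov's integral test decides whether it is singular with respect to a given Hausdorff measure. The main tool is a factorization across scales whose errors are summable and whose failure probabilities are smaller than every power of $1/\log\e^{-1}$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}

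\noindent
Consider the stochastic heat equation
\[
\partial_sZ=\tfrac12\Delta Z+\beta\xi Z,\qquad s>0,\ x\in\R^2,
\]
driven by space-time white noise $\xi$. Dimension two is critical for this equation, and a solution has to be defined by regularizing the noise while $\beta$ tends to zero logarithmically. Bertini and Cancrini \cite{BC} found a window of such tunings in which the covariance has a nontrivial limit. Caravenna, Sun and Zygouras \cite{CSZ} proved that directed polymer partition functions converge in this window. The limit is a family $\sZ^\vartheta_{s,u}(dx,dy)$, $s\le u$, of random measures on $\R^2\times\R^2$, called the critical 2D stochastic heat flow (SHF). The parameter $\vartheta\in\R$ is the position in the window. An axiomatic description was given by Tsai \cite{Tsai}. This paper concerns the small-scale geometry of the point-to-plane measure
\[
\mu(dx):=\sZ^\vartheta_{0,1}(dx,\R^2).
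\]

\step{Intermittency.}
The mean of $\mu$ is Lebesgue measure, but $\mu$ is almost surely singular \cite{CSZsing}. To quantify this, set
\[
F_\e(x):=\frac{\mu(B(x,\e))}{\pi\e^2},\qquad t=t(\e):=\log\log\e^{-1}.
\]
Gu and Tsai \cite{GT} proved, for heat kernel averages, that the logarithm of the local density at a fixed point is asymptotically Gaussian with mean $-(1+o(1))t/2$ and variance $t$. Ganguly and Nam \cite{GN} located the mass. They showed that, for each small $\eta>0$, almost surely $\e^{-2}(\log\e^{-1})^{-1/2+\eta}$ balls of radius $\e$ can capture all but $o(1)$ of the mass of the unit square, while $\e^{-2}(\log\e^{-1})^{-1/2-\eta}$ balls capture only $o(1)$.

\step{Moments and logarithms.}
Integer moments of $F_\e$ were studied in \cite{LZ} and fractional moments in \cite{BTZ}. Liu and Xie \cite{LX} then proved that $\E F_\e(0)^\gamma$ is comparable to $(\log\e^{-1})^{\gamma(\gamma-1)/2}$ for every real $\gamma$. This gives a short second proof of the key estimate of \cite{GN}, with an explicit rate \cite[Remark 1.11]{LX}. In \cite{KPZ} the centered logarithm of the smoothed SHF was shown to converge to a random distribution, the critical 2D KPZ process. The maximum of the polymer partition function in the critical window is studied in \cite{CNZ}.

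\medskip
These results leave the covering number undetermined by a diverging factor. They also leave open the comparison of $\mu$ with Hausdorff measures, for which \cite{GN} proposes the gauge $\sh_*(r)=r^2(\log r^{-1})^{1/2}$. We settle both questions.

\subsection{Main results}
Fix $\vartheta\in\R$ and let $\Q=[0,1]^2$. Balls are closed, $\Phi$ and $\varphi$ are the standard Gaussian distribution function and density, and $\sim$ means that the ratio tends to one as $\e\to0$. Define
\begin{align*}
\mathsf M_\e(n)&:=\sup\{\mu(\Q\cap U):U\text{ is a union of at most $n$ balls of radius }\e\},\\
\mathsf N_\e(q)&:=\min\{n\in\mathbb N:\mathsf M_\e(n)\ge q\,\mu(\Q)\}.
\end{align*}
Two kinds of constants appear. The random ones are
\begin{equation}\label{eq:W}
W(\gamma):=\lim_{\e\to0}(\log\e^{-1})^{-\gamma(\gamma-1)/2}\int_\Q F_\e^\gamma\,dx,\qquad H(\gamma):=\frac{W'(\gamma)}{W(\gamma)}.
\end{equation}
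Theorem \ref{thm:levels} below shows that $W$ exists and is positive and analytic. We have $W(1)=\mu(\Q)$, and $H(1)$ is a renormalized entropy:
\[
H(1)=\lim_{\e\to0}\Big(\frac1{\mu(\Q)}\int_\Q F_\e\log F_\e\,dx-\frac t2\Big).
\]
The deterministic constants account for the fact that balls do not tile the plane:
\begin{equation}\label{eq:K}
K(\gamma):=\frac{\pi}{\sqrt{12}}\int_0^1\frac{u^{\gamma-1}\,du}{\cos^2(\pi(1-u)/6)}\quad(\gamma>0),\qquad \kappa:=e^{-K'(1)-1}\approx1.086.
\end{equation}

\begin{theorem}\label{thm:main}
Almost surely, the following hold as $\e\to0$.
\begin{enumerate}
\item[\rm(i)] For every $q\in(0,1)$, with $a_q=\Phi^{-1}(q)$,
\[
\mathsf N_\e(q)\sim\frac{\kappa\,\mu(\Q)\,e^{-H(1)}\varphi(a_q)}{\pi\e^2}\cdot\frac{e^{a_q\sqrt t}}{\sqrt{t\log\e^{-1}}}.
\]
\item[\rm(ii)] For every $\gamma\in(0,\infty)\setminus\{1\}$, with $n_\e=\e^{-2}(\log\e^{-1})^{-\gamma^2/2}$,
\[
\frac{\pi\gamma}{|\gamma-1|}\Big(\frac{K(\gamma)W(\gamma)}{\pi\sqrt{2\pi t}}\Big)^{1/\gamma}(\log\e^{-1})^{-(\gamma-1)^2/2}\sim
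\begin{cases}\mu(\Q)-\mathsf M_\e(n_\e),&\gamma<1,\\ \mathsf M_\e(n_\e),&\gamma>1.\end{cases}
\]
\end{enumerate}
\end{theorem}

\begin{remark}
Taking $\gamma=\sqrt{1\mp2\eta}$ in (ii) gives both parts of \cite[Theorem 1.1]{GN} and identifies the optimal $o(1)$ term in each. Part (i) gives the exact range in which those statements hold. Indeed, by (i) and monotonicity, for any real numbers $a(\e)$,
\[
\mathsf M_\e\big(\e^{-2}(\log\e^{-1})^{-1/2}e^{a(\e)\sqrt t}\big)=\mu(\Q)\,\Phi(a(\e))+o(1).
\]
So almost all the mass can be captured if and only if $a(\e)\to+\infty$, and only a vanishing amount can be captured if and only if $a(\e)\to-\infty$.
\end{remark}

We next allow balls of different radii. A \emph{gauge} is a deterministic nondecreasing function $\sh:(0,1)\to(0,\infty)$ with $\sh(0+)=0$, and $\cH^\sh$ is the associated Hausdorff measure.

\begin{theorem}\label{thm:haus}
For every gauge $\sh$, one of the following two statements has probability one.
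\begin{enumerate}
\item[\rm(A)] The restriction of $\mu$ to $\Q$ is carried by a set of zero $\cH^\sh$ measure.
\item[\rm(B)] Every Borel subset of $\Q$ of $\sigma$-finite $\cH^\sh$ measure is $\mu$-null.
\end{enumerate}
Suppose that $\sh(\e)=\e^2(\log\e^{-1})^{1/2}\exp(\sqrt t\,g(t))$ for small $\e$, with $g\ge0$ nondecreasing. Then {\rm(A)} holds if and only if
\begin{equation}\label{eq:test}
\int^\infty\frac{1+g(t)}{t}\,e^{-g(t)^2/2}\,dt=\infty.
\end{equation}
\end{theorem}

\begin{remark}
The dichotomy says that $\mu$ has no exact gauge: it is never comparable to the restriction of $\cH^\sh$ to a set of finite measure. The gauge $\sh_*$ falls under (A). So does $\sh_*(\e)\exp\sqrt{c\,t\log\log t}$ for $c\le2$, while (B) holds for $c>2$.
\end{remark}

These theorems follow from two descriptions of the field $\log F_\e$. The first gives its distribution in space at a single scale.

\begin{theorem}\label{thm:levels}
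Almost surely, the following hold as $\e\to0$.
\begin{enumerate}
\item[\rm(i)] The first limit in \eqref{eq:W} exists locally uniformly for complex $\gamma$ with $|\operatorname{Im}\gamma|<1/10$. The analytic function $W$ is positive on $\R$.
\item[\rm(ii)] Locally uniformly in $\gamma\in\R$ and uniformly in $y\in\R$,
\[
e^{-\gamma(\gamma-1)t/2}\int_\Q F_\e^\gamma\,\one\{\log F_\e\le(\gamma-\tfrac12)t+y\}\,dx=W(\gamma)\,\Phi\Big(\frac{y-H(\gamma)}{\sqrt t}\Big)+O(1/t).
\]
\item[\rm(iii)] For every $\gamma>0$,
\[
\big|\{x\in\Q:F_\e(x)>(\log\e^{-1})^{\gamma-1/2}\}\big|\sim\frac{W(\gamma)}{|\gamma|\sqrt{2\pi t}}\,(\log\e^{-1})^{-\gamma^2/2}.
\]
For $\gamma<0$ the same holds with the inequality reversed.
\end{enumerate}
All three statements remain true, with a deterministic function in place of $W$, if integration over $x\in\Q$ is replaced by expectation at $x=0$.
\end{theorem}

\begin{remark}
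The last sentence upgrades the two-sided moment bounds of \cite{LX}, which we use as an input, to asymptotic equivalences. For ball averages it also gives the large deviation probabilities at every logarithmic level, with their prefactors. The upper tail problem at general levels was raised in \cite[Section 2]{GN}.
\end{remark}

The second description follows one point through all scales. Let $\widehat\P$ be the rooted probability measure on pairs (realization, point), defined by $\widehat\E\,\Xi=\E\int_\Q\Xi(x)\,\mu(dx)$.

\begin{theorem}\label{thm:BM}
On an extension of the space carrying $\widehat\P$ there are a standard Brownian motion $\sB$ and a finite random variable $\zeta$ such that, almost surely as $\e\to0$,
\[
\log F_\e(x)=\frac t2+\sB_t+\zeta+o(1).
\]
\end{theorem}

\subsection{Idea of the proof}
As in \cite{CD,GT,GN}, we compare the local density with a product of independent partition functions on disjoint time intervals. For our purposes the errors in this comparison must be summable over the blocks. They must also be small outside events of probability less than any power of $1/\log\e^{-1}$, since the level sets that matter are only polynomially rare in $\log\e^{-1}$.

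\step{Long blocks and short windows.}
We cut time at $s_k=e^{-k^6}$. The $k$-th block has variance about $6/k$. Near $s_k$ we place consecutive windows whose endpoints have ratio $e^k$. Averaging out the noise in one window factorizes the partition function up to an exponentially small error, and the noise in a window has variance only $O(k^{-5})$. Erasing the noise in a short interval and factorizing at two times is also central in \cite{KPZ}. Here we expand according to the nearest averaged window on each side of $s_k$. The remainder involves $J$ consecutive centered windows. Taking $J$ large makes it smaller than any given power of $k$, by a second moment computation alone.

This gives an error bound in terms of the partition functions at neighboring scales. To make it a relative error, we show that these are comparable. If they failed to be comparable for many consecutive blocks, the partition function would decay faster than its negative moments allow.

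\step{From the product to the theorems.}
The law of $\log F_\e(x)$ for uniform $x\in\Q$ then solves a heat equation in $t$, up to exponentially small errors. A deterministic argument yields Theorem \ref{thm:levels}. It is modeled on the analysis of branching random walk profiles through analytic limits \cite{Big,KMS}. Since $\mu$ is nearly uniform on squares much larger than $\e$, the best placement of balls is locally hexagonal, by a theorem of Fejes T\'oth. A Lagrange multiplier then gives Theorem \ref{thm:main}.

Under the rooted measure, a device that goes back to \cite{KP}, the blocks are independent up to an absolutely continuous change of law. This gives Theorem \ref{thm:BM}. The passage from an almost sure invariance principle to an integral test for Hausdorff measures follows the pattern of \cite{PUZ}.

\section{Key intermediate statements}

\subsection{Critical 2D SHF}
Let $p_s(x)=(2\pi s)^{-1}e^{-|x|^2/2s}$. We use the normalization of \cite{Tsai,GT}, in which $\E\sZ_{s,u}(dx,dy)=p_{u-s}(y-x)\,dx\,dy$, and we usually drop $\vartheta$. As in \cite{GT}, $f\bl\sZ_{s,u}$ and $\sZ_{s,u}\br g$ denote integration in the first and second variable. For a probability density $f$ put
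\[
Z_{s,u}(f):=f\bl\sZ_{s,u}\br1,\qquad Z_{s,s}(f):=1.
\]
Thus $F_r(0)=Z_{0,1}(U_r)$, where $U_r$ is the uniform density on $B(0,r)$. We use the following known facts.

\step{(F1) Flow property} \cite{CSZ,CM,Tsai}.
The law of the SHF is invariant under translations of space and time, and $Z^\vartheta_{0,\tau}(p_\sigma)$ has the law of $Z^{\vartheta+\log\tau}_{0,1}(p_{\sigma/\tau})$. Let $\cF_{a,b}$ be generated by the flow within $[a,b]$. These $\sigma$-fields are independent for intervals with disjoint interiors. Moreover $\sZ_{s,u}=\sZ_{s,a}\bullet\sZ_{a,u}$, where $\bullet$ is an $L^2$ limit of mollified compositions.

Write $\sE_{a,b}$ for conditional expectation given $\cF_{0,a}\vee\cF_{b,1}$. It replaces $\sZ_{a,b}$ by its mean, so for $s\le a<b\le u$,
\begin{equation}\label{eq:erase}
\sE_{a,b}Z_{s,u}(f)=\iint(f\bl\sZ_{s,a})(dy)\,p_{b-a}(y'-y)\,(\sZ_{b,u}\br1)(dy').
\end{equation}
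For intervals with disjoint interiors, these operators are commuting orthogonal projections.

\step{(F2) Second moments} \cite[Section 2]{GT}.
Let $\sj(\tau)=\int_0^\infty\tau^{a-1}e^{\vartheta a}\,\Gamma(a)^{-1}da$ and $\sJ(\tau)=\int_0^\tau\sj$. For $\tau\le1$,
\begin{equation}\label{eq:j}
\sj(\tau)\le\frac{C}{\tau\log^2(e/\tau)},\qquad \sJ(\tau)=\frac1{\log(e/\tau)}+O\Big(\frac1{\log^2(e/\tau)}\Big).
\end{equation}
The second formula follows from $\sJ(\tau)=\int_0^\infty(\tau e^\vartheta)^a\,\Gamma(1+a)^{-1}da$. In the difference of the two spatial variables, the second moment kernel of the centered flow over a time $\tau$ is
\[
\mathsf w_\tau(x,y)=4\pi\iint_{0<a<b<\tau}p_{2a}(x)\,\sj(b-a)\,p_{2(\tau-b)}(y)\,da\,db.
\]
That of the flow itself is $\mathsf q_\tau(x,y)=p_{2\tau}(y-x)+\mathsf w_\tau(x,y)$. Second moments of $\bullet$-products are obtained by composing these kernels. In particular,
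\begin{equation}\label{eq:var}
\Var Z_{s,u}(p_s)=\int_s^u\sJ(u-a)\frac{da}a,\qquad\int_{\R^2}\Cov\big(Z_{s,u}(p_s),Z_{s,u}(p_s(\cdot-x))\big)dx\le Cu.
\end{equation}

\step{(F3) High moments on short intervals.}
For each even $h$ there are $c,C>0$ with the following property. If $\tau=u-s\le c$, $4\sigma\le\tau$, $\log(\tau/\sigma)\le c\log(1/\tau)$ and $f\le4p_\sigma$ is a probability density, then
\begin{equation}\label{eq:high}
\|Z_{s,u}(f)-1\|_h\le C\Big(\frac{\log(\tau/\sigma)}{\log(1/\tau)}\Big)^{1/2}.
\end{equation}
For $f=p_\sigma$ this is \cite[Corollary B.3]{GT} after the scaling in (F1); see also \cite[Section 3.2]{GN}. The general case follows because the moment kernels of the centered flow are nonnegative. They are sums of integrals of products of heat kernels and $\sj$; see \cite{GQT} and \cite[Appendix B]{GT}.

\step{(F4) Moments of small balls} \cite[Theorem 1.8]{LX}.
For every $\gamma\in\R$ and all small $\e$,
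\[
\E F_\e(0)^\gamma\le C_\gamma(\log\e^{-1})^{\gamma(\gamma-1)/2}.
\]
In particular, almost surely every ball has positive mass.

\step{(F5) Association.}
Every finite family of variables $Z_{s,u}(f)$ is associated, meaning that bounded nondecreasing functions of the family have nonnegative covariance. Indeed, polymer partition functions are increasing functions of independent variables, and association passes to limits in law \cite{EPW}. For an associated square integrable pair and Lipschitz functions $\phi,\phi'$, Newman's inequality \cite{New} states that
\begin{equation}\label{eq:newman}
|\Cov(\phi(X),\phi'(X'))|\le\Lip(\phi)\Lip(\phi')\Cov(X,X').
\end{equation}

\subsection{Key notation}
For $k\ge3$ and $i\in\mathbb Z$ set
\[
s_k:=e^{-k^6},\qquad u_{k,i}:=s_ke^{ik},\qquad t_k:=\log(k^6/2),\qquad v_k:=t_k-t_{k-1}=\frac6k+O(k^{-2}).
\]
We say that $\e$ has \emph{level} $k$ if $s_{k+2}<\e^2\le s_{k+1}$. Then $t=t_k+O(1/k)$, and $k$ is comparable to $e^{t/6}$. Events indexed by $k$ hold \emph{with overwhelming probability} (w.o.p.) if for every $N$ they fail with probability $O(k^{-N})$, uniformly in any other parameters. Constants $c,C$ may change from line to line and do not depend on $k$ or $\e$.

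Define
\[
m_u(x):=Z_{u,1}(p_u(\cdot-x)),\qquad X_k(x):=m_{s_k}(x),\qquad G_k(x):=Z_{s_k,u_{k-1,-1}}(p_{s_k}(\cdot-x)),
\]
and let $Y_k(x):=\chi(G_k(x))$, where $\chi(g)=\log\max(\frac12,\min(g,2))$. We omit $x$ when $x=0$. The field $Y_k$ is $\cF_{s_k,s_{k-1}}$-measurable, and
\begin{equation}\label{eq:mart}
\E[\mu(dx)\mid\cF_{s_k,1}]=X_k(x)\,dx.
\end{equation}
A pair $(s,f)$ is \emph{admissible at level $k$} if it equals $(\sigma,p_\sigma)$ or $(0,U_{\sqrt\sigma})$ for some $\sigma\in[s_{k+3},s_ke^{-k^2}]$. In both cases $f\le4p_\sigma$.

Let $\rho_t$ be the random law of $\log F_\e(x)$ for uniform $x\in\Q$. Let $\cN_\Delta$ be the Gaussian law with mean $-\Delta/2$ and variance $\Delta$. For probability measures on $\R$, write $\rho\approx_{\delta,\eta}\rho'$ if for all $y$,
\[
\rho(-\infty,y]\le\rho'(-\infty,y+\delta]+\eta\quad\text{and}\quad\rho'(-\infty,y]\le\rho(-\infty,y+\delta]+\eta.
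\]
This holds if there is a coupling within distance $\delta$ outside an event of probability $\eta$. The parameters add under composition, and the relation is preserved by convolution with a common law.

For a finite collection $\cC$ of balls, let $[\cC]$ be the part of $\Q$ that it covers. For a finite measure or density $g$ on $\Q$ and $\lambda>0$, put
\[
\Psi^+_r(g,\lambda):=\sup_\cC\big\{g([\cC])-\lambda\pi r^2|\cC|\big\},\qquad\Psi_r^-(g,\lambda):=g(\Q)-\Psi_r^+(g,\lambda),
\]
where the balls have radius $r$. For a density $g$, put
\[
I^+(g,\lambda):=\int_\Q g\,\omega(\log(g/\lambda))\,dx,\qquad I^-(g,\lambda):=\int_\Q g\,dx-I^+(g,\lambda),
\]
where $\omega(v):=\sqrt3\tan\big(\frac\pi6(1-e^{-v})\big)$ for $v\ge0$ and $\omega(v):=0$ for $v<0$.

\subsection{Intermediate propositions}
The first statement is the factorization across scales.

\begin{proposition}[Decoupling]\label{prop:dec}
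If $(s,f)$ is admissible at level $k$, then w.o.p.
\[
\Big|\frac{Z_{s,1}(f)}{X_k}-Z_{s,u_{k,-1}}(f)\Big|\le k^{-2}.
\]
\end{proposition}

The second says that $\rho_t$ nearly solves a heat equation with drift.

\begin{proposition}[Gaussian evolution]\label{prop:heat}
Almost surely, the following hold.
\begin{enumerate}
\item[\rm(a)] For every $\gamma\in\R$ there is $C$ such that $\int e^{\gamma y}\rho_t(dy)\le e^{Ct}$ for all large $t$.
\item[\rm(b)] For every $N$, all large $t$ and all $t'\in[t/4,t/2]$, we have $\rho_t\approx_{\delta,\eta}\rho_{t'}*\cN_{t-t'}$ with $\delta=e^{-t/100}$ and $\eta=e^{-Nt}$.
\end{enumerate}
Both statements also hold for $\E\rho_t$, the law of $\log F_\e(0)$.
\end{proposition}

The third reduces the covering problem to $\rho_t$.

\begin{proposition}[Reduction to level sets]\label{prop:cover}
Let $\delta=e^{-t/20}$. Almost surely, for every $N$, all small $\e$, all $\lambda>0$ and either sign,
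\[
e^{-\delta}\min_{|\theta|\le\delta}I^\pm(F_\e,\lambda e^\theta)-e^{-Nt}\le\Psi^\pm_\e(\mu,\lambda)\le e^{\delta}\max_{|\theta|\le\delta}I^\pm(F_\e,\lambda e^\theta)+e^{-Nt}.
\]
\end{proposition}

\subsection{Organization of the article}
Section \ref{sec:err} contains the estimates for blocks and windows. Propositions \ref{prop:dec} and \ref{prop:heat} are proved in Sections \ref{sec:dec} and \ref{sec:heat}. Section \ref{sec:levels} proves Theorem \ref{thm:levels}, and Section \ref{sec:cover} proves Proposition \ref{prop:cover} and Theorem \ref{thm:main}. Theorems \ref{thm:BM} and \ref{thm:haus} are proved in Section \ref{sec:haus}. The appendices contain two deterministic lemmas.

\section{Error terms and moments}\label{sec:err}

\subsection{Concentration of the blocks}
Fix $J$ and an even $h$. Let $(s,f)$ be admissible at level $k$, and let $|i|,|i'|\le J+1$ with $i<i'$. For large $k$, \eqref{eq:high} gives
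\begin{equation}\label{eq:blocks}
\|Z_{s,u_{k,i}}(f)-1\|_h\le Ck^{-1/2},\qquad\|Z_{u_{k,i},u_{k,i'}}(p_{u_{k,i}})-1\|_h\le Ck^{-5/2}.
\end{equation}
Indeed, $\log(1/\tau)$ is comparable to $k^6$, while $\log(\tau/\sigma)$ is $O(k^5)$ in the first case and $O(k)$ in the second. By Markov's inequality, bounds with any smaller exponents hold w.o.p.

\begin{lemma}\label{lem:Y}
We have $\|Y_k\|_h\le C_hk^{-1/2}$ for every $h$, and $\E e^{Y_k}=1+O(k^{-2})$. Up to errors $O(k^{-3/2})$, the variable $Y_k$ has mean $-v_k/2$ and variance $v_k$. Under the tilted law $e^{Y_k}d\P/\E e^{Y_k}$ it has mean $v_k/2$ and variance $v_k$, with the same errors.
\end{lemma}

\begin{proof}
Put $u=u_{k-1,-1}$ and $\ell=\log(e/u)$. By \eqref{eq:j}, for $0<a<u$,
\[
|\sJ(u-a)-\ell^{-1}|\le C\ell^{-2}\Big(1+\log\frac u{u-a}\Big).
\]
Since $\int_0^u\log\frac u{u-a}\,\frac{da}a$ is an absolute constant, \eqref{eq:var} yields
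\[
\Var G_k=\ell^{-1}\log(u/s_k)+O(k^{-7})=v_k+O(k^{-2}).
\]
Also $\E G_k=1$, and $\|G_k-1\|_h\le Ck^{-1/2}$ by \eqref{eq:blocks} at level $k-1$. For all $y\ge-1$ we have
\[
|\chi(1+y)|\le2|y|,\qquad\chi(1+y)=y-\tfrac12y^2+O(|y|^3),\qquad e^{\chi(1+y)}=1+y+O(y^4).
\]
This proves the claims under $\P$. For the tilted law, use that $Y_k$ is bounded, so that $Y_ke^{Y_k}=Y_k+Y_k^2+O(|Y_k|^3)$ and $Y_k^2e^{Y_k}=Y_k^2+O(|Y_k|^3)$.
\end{proof}

\subsection{One averaged window}

\begin{lemma}\label{lem:one}
Let $f$ be a probability density, $0\le s\le a\le b/2$ and $0<b\le u\le1$. Then
\[
\big\|\sE_{a,b}Z_{s,u}(f)-Z_{s,a}(f)\,Z_{b,u}(p_b)\big\|_1\le\frac C{\sqrt b}\Big(\sqrt a+\int|y|f(y)\,dy\Big).
\]
\end{lemma}

\begin{proof}
The product $Z_{s,a}(f)Z_{b,u}(p_b)$ is the right side of \eqref{eq:erase} with $p_{b-a}(y'-y)$ replaced by $p_b(y')$. The two random measures there are positive and independent, with mean densities $f*p_{a-s}$ and $1$. So the norm is at most
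\[
\int(f*p_{a-s})(y)\,\|p_{b-a}(\cdot-y)-p_b\|_{L^1(\R^2)}\,dy.
\]
The inner norm is at most $C(|y|/\sqrt b+a/b)$.
\end{proof}

\begin{lemma}\label{lem:apriori}
For fixed $A>6$ and $u\in[s_k,s_{k-1}]$, we have $\P(m_u\notin[k^{-A},k^A])=O(k^{6-A})$. Moreover,
\begin{equation}\label{eq:osc}
\E X_k^2\le Ck^6,\qquad\E\sup_{|x|\le e^{-k}\sqrt{s_k}}|X_k(x)-X_k(0)|\le Ce^{-k}.
\end{equation}
\end{lemma}

\begin{proof}
The upper tail follows from $\E m_u=1$. For the lower tail let $\widetilde m=\sE_{0,u}F_u(0)$. Lemma \ref{lem:one} gives $\|\widetilde m-m_u\|_1\le C\sqrt u$. By Jensen's inequality and (F4), $\E\widetilde m^{-1}\le\E F_u(0)^{-1}\le Ck^6$. Hence $\P(m_u<k^{-A})\le Ck^{6-A}+Ck^A\sqrt u$.

The first bound in \eqref{eq:osc} follows from \eqref{eq:var}. The second follows from $|p_s(y-x)-p_s(y)|\le C|x|s^{-1/2}p_{4s}(y)$, valid for $|x|\le\sqrt s$.
\end{proof}

\subsection{Many centered windows}

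\begin{lemma}\label{lem:many}
Fix $J\ge1$, and let $(s,f)$ be admissible at level $k$. Let $\tau_0<\dots<\tau_J$ be consecutive terms of $(u_{k,i})_{|i|\le J+1}$. For large $k$,
\[
\Big\|\prod_{i=1}^J(1-\sE_{\tau_{i-1},\tau_i})\,Z_{s,1}(f)\Big\|_2^2\le C_Jk^{6-5J}.
\]
\end{lemma}

\begin{proof}
The product centers the flow in each window. By (F2) and $f\le4p_\sigma$, the left side is at most
\begin{equation}\label{eq:chain}
16\,\big\langle p_{2\sigma},\ \mathsf q_{\tau_0-s}\,\mathsf w_{\tau_1-\tau_0}\cdots\mathsf w_{\tau_J-\tau_{J-1}}\,\mathsf q_{1-\tau_J}1\big\rangle.
\end{equation}
For $b<\tau_i$ put $T_i(b)=\langle p_{2(\tau_i-b)},\mathsf w_{\tau_{i+1}-\tau_i}\cdots\mathsf w_{\tau_J-\tau_{J-1}}\mathsf q_{1-\tau_J}1\rangle$. Since $4\pi\langle p_{2a},p_{2a'}\rangle=1/(a+a')$,
\[
T_J(b)=1+\int_{\tau_J}^1\frac{\sJ(1-a)}{a-b}\,da,\qquad T_{i-1}(b)=\iint_{\tau_{i-1}<a<b'<\tau_i}\frac{\sj(b'-a)}{a-b}\,T_i(b')\,da\,db'.
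\]
Let $\phi_i(b)=(\tau_i/(\tau_i-b))^{1/2}$ for $0\le b<\tau_i$. Then $T_J\le Ck^6\phi_J$. We claim that
\begin{equation}\label{eq:schur}
\int_a^{\tau_i}\sj(b'-a)\phi_i(b')\,db'\le Ck^{-6}\phi_i(a),\qquad\int_{\tau_{i-1}}^{\tau_i}\frac{\phi_i(a)}{a-b}\,da\le Ck\,\phi_{i-1}(b)
\end{equation}
for $0\le a<\tau_i$ and $0\le b<\tau_{i-1}$.

For the first bound, split at the midpoint of $[a,\tau_i]$. On the left half, $\phi_i(b')\le\sqrt2\phi_i(a)$ and $\sj$ has integral at most $Ck^{-6}$. On the right half, $\sj\le Ck^{-12}/(\tau_i-a)$ and $\phi_i$ has integral at most $2(\tau_i-a)\phi_i(a)$. For the second bound, the range $a>\tau_i/2$ contributes $O(1)$. The remaining range contributes at most
\[
\sqrt2\log\frac{\tau_i}{\tau_{i-1}-b}=\sqrt2\,\big(k+2\log\phi_{i-1}(b)\big).
\]

By \eqref{eq:schur} and induction, $T_0\le Ck^{6-5J}\phi_0$ on $[0,\tau_0)$. Since $T_0$ is increasing and $s-\sigma\le0$, the inner product in \eqref{eq:chain} equals
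\[
T_0(s-\sigma)+\iint_{s<a<b'<\tau_0}\frac{\sj(b'-a)}{a-s+\sigma}\,T_0(b')\,da\,db'\le Ck^{6-5J}\Big(1+k^{-6}\log\frac{\tau_0}\sigma\Big).
\]
Finally $\log(\tau_0/\sigma)=O(k^5)$.
\end{proof}

\section{Expansion of the partition function across a gap}\label{sec:dec}

\begin{proof}[Proof of Proposition \ref{prop:dec}]
For an integer $J$ to be chosen, let $m_k^*=\max_{0\le j\le J}m_{u_{k,j}}$.

\step{Step 1. An additive estimate.}
We show that if $J\ge N+2$, then with probability $1-O(k^{-N})$,
\begin{equation}\label{eq:additive}
|Z_{s,1}(f)-Z_{s,u_{k,-1}}(f)X_k|\le k^{-7/3}m_k^*+k^{-N}.
\end{equation}
Write $u_i=u_{k,i}$, $\sE_i=\sE_{u_{i-1},u_i}$ and $Z=Z_{s,1}(f)$. Let $\Pi_+=\prod_{i=1}^J(1-\sE_i)$ and $\Pi_-=\prod_{i=-J}^{-1}(1-\sE_i)$. Telescoping gives
\[
1-\Pi_+=\sum_{j=1}^J\sE_j\prod_{0<i<j}(1-\sE_i),\qquad1-\Pi_-=\sum_{l=-J}^{-1}\sE_l\prod_{l<i<0}(1-\sE_i).
\]
Therefore
\begin{equation}\label{eq:expansion}
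Z=\sE_0Z+\sum_{-J\le l<0<j\le J}\ \prod_{l<i<j}(1-\sE_i)\,\sE_l\sE_jZ+R,
\end{equation}
where $R=(1-\sE_0)(\Pi_++(1-\Pi_+)\Pi_-)Z$. By Lemma \ref{lem:many}, $\|R\|_2\le Ck^{3-5J/2}$.

Lemma \ref{lem:one} shows that, up to errors of $L^1$ norm $O(e^{-k/2})$,
\[
\sE_0Z=Z_{s,u_{-1}}(f)X_k,\qquad\sE_l\sE_jZ=Z_{s,u_{l-1}}(f)\,Z_{u_l,u_{j-1}}(p_{u_l})\,m_{u_j}.
\]
For the second identity, apply the lemma first to $\sE_j$ and then to $\sE_lZ_{s,u_{j-1}}(f)$. The second error is multiplied by $m_{u_j}$, which is independent of it and has mean one.

The operators $1-\sE_i$ with $l<i<j$ act only on the middle factor. Thus \eqref{eq:expansion} becomes
\[
Z-Z_{s,u_{-1}}(f)X_k=\sum_{l,j}Z_{s,u_{l-1}}(f)\,D_{l,j}\,m_{u_j}+R',\qquad D_{l,j}:=\prod_{l<i<j}(1-\sE_i)\,Z_{u_l,u_{j-1}}(p_{u_l}),
\]
with $\|R'\|_1\le Ck^{-2N}$. The product defining $D_{l,j}$ contains $1-\sE_0$, so it annihilates constants. By \eqref{eq:blocks}, $\|D_{l,j}\|_h\le Ck^{-5/2}$ for every $h$. Hence w.o.p.\ all $|D_{l,j}|\le k^{-7/3}/(2J^2)$ and all $Z_{s,u_{l-1}}(f)\le2$. Markov's inequality for $R'$ gives \eqref{eq:additive}.

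\step{Step 2. Neighboring scales are comparable.}
Given a positive integer $N$, let $A=N+6$, $J=A+5$ and $n_0=2A+1$. Consider $k-n_0\le n\le k$ and $0\le j\le J$. For large $k$, the pair $(u_{n+1,j},p_{u_{n+1,j}})$ is admissible at level $n$. Apply Lemma \ref{lem:apriori}, \eqref{eq:blocks}, and Step 1 with exponent $A+3$. With probability $1-O(k^{-N})$, for all these $n$ and $j$,
\begin{equation}\label{eq:cone}
n^{-A}\le m_n^*\le n^A,\qquad|m_{u_{n+1,j}}-g_{n,j}X_n|\le2n^{-7/3}m_n^*,
\end{equation}
where $|g_{n,j}-1|\le1/10$. Here the additive error $n^{-A-3}$ has been absorbed using $m_n^*\ge n^{-A}$.

Work on this event, and call $n$ good if $m_n^*\le nX_n$. If $n$ is good, then \eqref{eq:cone} puts every $m_{u_{n+1,j}}$ in $[0.8X_n,1.2X_n]$. So $m_{n+1}^*\le2X_{n+1}$, and $n+1$ is good. If $n$ is not good, then \eqref{eq:cone} gives $m_{n+1}^*\le2m_n^*/n$.

If none of $k-n_0,\dots,k-1$ were good, we would have $m_k^*\le Ck^{A-n_0}=Ck^{-A-1}$. For large $k$ this contradicts \eqref{eq:cone}. So one of them is good, hence $k-1$ is good, and $m_k^*\le2X_k$.

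\step{Step 3. Conclusion.}
Apply \eqref{eq:additive} with exponent $A+3$ to the given pair $(s,f)$. With probability $1-O(k^{-N})$ its right side is at most $4k^{-7/3}X_k\le k^{-2}X_k$. Since $N$ is arbitrary, the proposition follows.
\end{proof}

Let $r_k=e^{-k}\sqrt{s_{k+2}}$. Call a point $x$ \emph{$k$-regular} if
\[
|\log F_r(x)-\log X_k(x)|\le k^{-1/3}\qquad\text{for all }r\in[r_k,\sqrt{s_{k+1}}].
\]

\begin{corollary}\label{cor:reg}
For each fixed $x$, w.o.p.\ every point of $B(x,r_k/k)$ is $k$-regular and
\begin{equation}\label{eq:incr}
|\log X_k(x)-\log X_{k-1}(x)-Y_k(x)|\le3k^{-2}.
\end{equation}
Let $\mathsf D_k$ be the set of $x\in\Q$ that are not $k$-regular or violate \eqref{eq:incr}. Almost surely, $|\mathsf D_k|\le k^{-N}$ for every $N$ and all large $k$.
\end{corollary}

\begin{proof}
We may take $x=0$. Proposition \ref{prop:dec} at level $k-1$ gives $|X_k/X_{k-1}-G_k|\le(k-1)^{-2}$ w.o.p. Also $|G_k-1|\le1/10$ w.o.p. This proves \eqref{eq:incr}.

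Take a geometric sequence of radii with ratio $1+1/k$ that spans $[r_k/2,2\sqrt{s_{k+1}}]$. It has $O(k^6)$ terms. By Proposition \ref{prop:dec}, \eqref{eq:blocks} and a union bound, w.o.p.\ $|F_r(0)/X_k-1|\le k^{-2/5}$ for every $r$ in the sequence. If $|x'|\le r_k/k$ and $r\ge r_k$, then
\[
B(0,(1-1/k)r)\subset B(x',r)\subset B(0,(1+1/k)r).
\]
Hence $F_r(x')=(1+O(k^{-2/5}))X_k$ for all such $x'$ and all $r\in[r_k,\sqrt{s_{k+1}}]$. By Lemma \ref{lem:apriori}, w.o.p.\ $X_k(x')=(1+O(1/k))X_k$ for all such $x'$. This proves regularity.

By Fubini's theorem, $\E|\mathsf D_k|=O(k^{-N-2})$ for every $N$. Markov's inequality and the Borel--Cantelli lemma give the last assertion.
\end{proof}

\section{Gaussian evolution of the heights}\label{sec:heat}

We use Sakhanenko's coupling \cite{Sak}; see \cite[Theorem B]{Shao}. For $h>2$, independent centered variables $\zeta_1,\dots,\zeta_n$ can be coupled with independent centered Gaussians $\zeta_i'$ of the same variances so that, for $y>0$,
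\begin{equation}\label{eq:sak}
\P\Big(\max_{m\le n}\Big|\sum_{i\le m}(\zeta_i-\zeta_i')\Big|>y\Big)\le C_hy^{-h}\sum_{i\le n}\E|\zeta_i|^h.
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:heat}]
It suffices to prove (a) for integer $\gamma$. By (F4) and the Borel--Cantelli lemma, almost surely $\int_\Q F_{2^{-i}}^\gamma\le i^C$ for large $i$. For $2^{-i-1}\le\e\le2^{-i}$ we have $\frac14F_{2^{-i-1}}\le F_\e\le4F_{2^{-i}}$, and (a) follows.

For (b), let $k$ and $n$ be the levels that correspond to $t$ and $t'$. Then $ck^{1/4}\le n\le Ck^{1/2}$. Below, $\eta$ denotes a quantity that is $O(k^{-N})$ for every $N$. Put $S(x)=\sum_{j=n+1}^kY_j(x)$. For uniform $x\in\Q$, let $\alpha_n$ and $\alpha_{n,k}$ be the random laws of $\log X_n(x)$ and $\log X_n(x)+S(x)$. Let $\mathcal S$ be the deterministic law of $S(0)$.

\step{Step 1. Replacing the density by a product.}
Remove the set $\mathsf D_n\cup\dots\cup\mathsf D_k$ and sum \eqref{eq:incr}. Corollary \ref{cor:reg} gives, almost surely for large $t$,
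\begin{equation}\label{eq:step1}
\rho_t\approx_{2n^{-1/3},\eta}\alpha_{n,k},\qquad\rho_{t'}\approx_{n^{-1/3},\eta}\alpha_n.
\end{equation}

\step{Step 2. Averaging in space.}
Let $\phi_y$ equal one on $(-\infty,y]$, vanish on $[y+1/k,\infty)$, and be linear in between. The field $S$ is independent of $\cF_{s_n,1}$. Given this $\sigma$-field, $\int\phi_y\,d\alpha_{n,k}$ has mean $\int\phi_y\,d(\alpha_n*\mathcal S)$.

The pair $(S(x),S(x'))$ is associated by (F5), because $\chi$ is nondecreasing. We apply \eqref{eq:newman} to this pair, then to each pair $(G_j(x),G_j(x'))$, and use \eqref{eq:var}. The conditional variance is at most
\[
k^2\iint_{\Q^2}\Cov(S(x),S(x'))\,dx\,dx'\le4k^2\sum_{j=n+1}^k\int_{\R^2}\Cov(G_j(0),G_j(x))\,dx\le Ck^3s_n.
\]
Now $s_n\le\exp(-ck^{3/2})$. By Chebyshev's inequality and the Borel--Cantelli lemma, almost surely
\[
\Big|\int\phi_y\,d\alpha_{n,k}-\int\phi_y\,d(\alpha_n*\mathcal S)\Big|\le e^{-k}
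\]
for all large $k$, all $n$ in the above range, and all $y\in k^{-1}\mathbb Z\cap[-2k,2k]$. By (a) and \eqref{eq:step1}, $\alpha_{n,k}$ gives mass $\eta$ to $\{|y|>k\}$. Monotonicity of distribution functions now yields
\begin{equation}\label{eq:step2}
\alpha_{n,k}\approx_{2/k,\eta}\alpha_n*\mathcal S.
\end{equation}

\step{Step 3. Gaussian approximation.}
By Lemma \ref{lem:Y},
\[
\E S(0)=-\frac{t-t'}2+O(n^{-1/2}),\qquad\Var S(0)=t-t'+O(n^{-1/2}).
\]
Also $\sum_{j>n}\E|Y_j-\E Y_j|^h\le Cn^{1-h/2}$. Use \eqref{eq:sak} with $y=n^{-1/4}/2$ and arbitrarily large $h$, and then correct the mean and variance of the Gaussian sum. The correction is $O(n^{-1/2})(1+|\mathsf g|)$ for a standard Gaussian $\mathsf g$. Thus
\begin{equation}\label{eq:step3}
\mathcal S\approx_{n^{-1/4},\eta}\cN_{t-t'}.
\end{equation}

Since $n^{-1/4}\le Ce^{-t/96}$, combining \eqref{eq:step1}--\eqref{eq:step3} proves (b). For $\E\rho_t$, part (a) is (F4). The analogue of \eqref{eq:step1} follows from Corollary \ref{cor:reg} at $x=0$, and \eqref{eq:step2} is replaced by the identity $\E\alpha_{n,k}=(\E\alpha_n)*\mathcal S$.
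\end{proof}

\section{Level sets of the SHF}\label{sec:levels}

This section uses only properties (a) and (b) of Proposition \ref{prop:heat}. It therefore applies both to $\rho_t$, on an event of probability one, and to $\E\rho_t$. Constants may depend on the realization. Put
\[
W_t(z):=e^{-z(z-1)t/2}\int e^{zy}\rho_t(dy).
\]

\begin{proof}[Proof of Theorem \ref{thm:levels}(i) and (ii)]
Fix $\Gamma>0$ and write $z=\gamma+i\beta$ with $|\gamma|\le\Gamma$. For $t'\in[t/4,t/2]$ let $\widetilde\rho=\rho_{t'}*\cN_{t-t'}$. Its Laplace transform is
\begin{equation}\label{eq:laplace}
\Lambda(z):=\int e^{zy}\widetilde\rho(dy)=e^{z(z-1)t/2}\,W_{t'}(z).
\end{equation}
By the Cauchy--Schwarz inequality and (a), $\Lambda(\gamma)\ge1/\Lambda(-\gamma)\ge e^{-Ct}$.

\step{Step 1. Comparison on test functions.}
Let $D(y)$ be the absolute difference of the distribution functions of $\rho_t$ and $\widetilde\rho$, and let $\delta=e^{-t/100}$. Properties (b) and (a) give, respectively,
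\[
D(y)\le\widetilde\rho(y-\delta,y+\delta]+e^{-Nt},\qquad D(y)\le e^{Ct-(\Gamma+1)|y|}.
\]
Use the first bound for $|y|\le At$ and the second elsewhere. Choosing $A$ and then $N$ large,
\[
\int e^{\gamma y}D(y)\,dy\le C\delta\Lambda(\gamma)+2At\,e^{(\Gamma A-N)t}+2e^{(C-A)t}\le C\delta\Lambda(\gamma).
\]
Suppose $\phi$ is locally Lipschitz and $|\phi(y)|+|\phi'(y)|\le Le^{\gamma y}$. Integration by parts gives
\begin{equation}\label{eq:testfn}
\Big|\int\phi\,d\rho_t-\int\phi\,d\widetilde\rho\,\Big|\le CL\delta\Lambda(\gamma).
\end{equation}

\step{Step 2. Convergence.}
Take $\phi(y)=e^{zy}$ with $|\beta|\le1/10$. By \eqref{eq:laplace} and \eqref{eq:testfn},
\begin{equation}\label{eq:cauchy}
|W_t(z)-W_{t'}(z)|\le C\delta e^{\beta^2t/2}W_{t'}(\gamma)\le Ce^{-t/200}W_{t'}(\gamma).
\end{equation}
First let $z$ be real, $t'=2^i$ and $t=2^{i+1}$. The relative errors are summable, so $W_{2^i}$ converges uniformly on $[-\Gamma,\Gamma]$ to a positive finite limit. In particular it is bounded there. Then \eqref{eq:cauchy} shows that $W_{2^i}$ converges uniformly on the rectangle $|\gamma|\le\Gamma$, $|\beta|\le1/10$. For $t\in[2^{i+1},2^{i+2}]$ use \eqref{eq:cauchy} with $t'=2^i$. We obtain $W_t=W+O(e^{-ct})$ on the rectangle, which proves (i).

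By Cauchy's estimates, the derivatives converge at the same rate on smaller rectangles. In particular $H_t:=W_t'/W_t=H+O(e^{-ct})$, locally uniformly on $\R$.

\step{Step 3. Fourier inversion.}
Let $t'=t/2$. Let $\widetilde\rho^{\,\gamma}$ be the image of the probability measure $e^{\gamma y}\widetilde\rho(dy)/\Lambda(\gamma)$ under $y\mapsto y-(\gamma-\frac12)t$. By \eqref{eq:laplace}, its characteristic function is
\[
e^{-\beta^2t/2}\,\frac{W_{t/2}(\gamma+i\beta)}{W_{t/2}(\gamma)}.
\]
This differs from $\exp(i\beta H_{t/2}(\gamma)-\beta^2t/2)$ by at most $C\beta^2e^{-\beta^2t/4}$. For $|\beta|\le1/20$ this follows from Taylor's formula. For $|\beta|>1/20$ it follows from $|W_{t/2}(\gamma+i\beta)|\le e^{\beta^2t/4}W_{t/2}(\gamma)$. The inversion formula now gives
\begin{equation}\label{eq:inv}
\sup_y\Big|\widetilde\rho^{\,\gamma}(-\infty,y]-\Phi\Big(\frac{y-H_{t/2}(\gamma)}{\sqrt t}\Big)\Big|\le C\int|\beta|e^{-\beta^2t/4}\,d\beta=O(1/t).
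\end{equation}

To return to $\rho_t$, bound the indicator of a half-line above and below by functions that are linear on an interval of length $1/t$. Multiply them by $e^{\gamma y}$ and apply \eqref{eq:testfn} with $L=Ct$. After division by $\Lambda(\gamma)$, the error is $O(t\delta)$. By \eqref{eq:inv}, an interval of length $1/t$ has $\widetilde\rho^{\,\gamma}$ measure $O(1/t)$. Replacing $W_{t/2}$ and $H_{t/2}$ by their limits proves (ii).
\end{proof}

\begin{corollary}\label{cor:local}
Let $\gamma\in\R$, and let $\phi:\R\to\R$ be integrable and of bounded variation. Uniformly in $|y|\le t^{1/4}$,
\[
\int_\Q F_\e^\gamma\,\phi\big(\log F_\e-(\gamma-\tfrac12)t-y\big)\,dx=\frac{W(\gamma)\,e^{\gamma(\gamma-1)t/2}}{\sqrt{2\pi t}}\Big(\int\phi+o(1)\Big).
\]
\end{corollary}

\begin{proof}
Divide by $e^{\gamma(\gamma-1)t/2}$ and integrate Theorem \ref{thm:levels}(ii) by parts. Up to $O(1/t)$ times the variation of $\phi$, the left side becomes
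\[
\frac{W(\gamma)}{\sqrt t}\int\phi(v)\,\varphi\Big(\frac{v+y-H(\gamma)}{\sqrt t}\Big)dv.
\]
Dominated convergence completes the proof.
\end{proof}

Theorem \ref{thm:levels}(iii) is the case $y=0$ and $\phi(v)=e^{-\gamma v}\one\{\gamma v>0\}$.

\section{Covering numbers}\label{sec:cover}

Let $\partial_r$ be the closed $r$-neighborhood of $\partial\Q$. Since $\E\mu(\partial_r)\le Cr$, the Borel--Cantelli lemma along dyadic $r$ shows that, almost surely for small $r$,
\begin{equation}\label{eq:bdry}
\Big|\int_\Q F_r\,dx-\mu(\Q)\Big|\le\mu(\partial_r)\le\sqrt r.
\end{equation}
In particular $W(1)=\mu(\Q)$. The formula for $H(1)$ in the introduction follows from $W_t'(1)\to W'(1)$.

\begin{proof}[Proof of Proposition \ref{prop:cover}]
Let $k$ be the level of $\e$ and let $r=r_k$, so that $r\le e^{-k}\e$.

\step{Step 1. From the measure to a density.}
Let $\cC$ consist of balls of radius $\e$. Let $\cC^\pm$ have the same centers and radius $\e\pm r$. By Fubini's theorem,
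\[
\int_{[\cC^-]}F_r\,dx-\mu(\partial_r)\le\mu([\cC])\le\int_{[\cC^+]}F_r\,dx+\mu(\partial_r).
\]
Put $\lambda_\pm=\lambda\e^2/(\e\pm r)^2$. By \eqref{eq:bdry}, for either sign $\star$, the quantity $\Psi^\star_\e(\mu,\lambda)$ lies between $\Psi^\star_{\e-r}(F_r,\lambda_-)$ and $\Psi^\star_{\e+r}(F_r,\lambda_+)$, up to an error $2\sqrt r$.

\step{Step 2. A piecewise constant approximation.}
Partition $\Q$ into squares of side $R=1/\lceil2e^k/\sqrt{s_k}\rceil$. Then $\e/R\le e^{-k}$ for large $k$. Let $g$ equal the average of $X_k$ on each square. By \eqref{eq:osc} and the Borel--Cantelli lemma, almost surely for large $k$,
\[
\|g-X_k\|_{L^1(\Q)}\le e^{-k/2},\qquad\int_\Q X_k^2\,dx\le k^8.
\]
Let $F$ be $F_r$ or $F_\e$. Proposition \ref{prop:heat}(a) gives $\int_\Q F^2\le k^C$. By Corollary \ref{cor:reg} and the Cauchy--Schwarz inequality, $\int_{\mathsf D_k}(F+X_k)=O(k^{-N})$ for every $N$. Points outside $\mathsf D_k$ are $k$-regular. So, with $\eta=k^{-1/3}$,
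\begin{equation}\label{eq:flat}
\|(F-e^\eta g)_+\|_{L^1(\Q)}+\|(g-e^\eta F)_+\|_{L^1(\Q)}=O(k^{-N}).
\end{equation}

\step{Step 3. Conclusion.}
Let $\Theta$ be one of the functionals $\Psi^\pm_\varrho$, $I^\pm$. It is nondecreasing and $1$-Lipschitz in the density with respect to the $L^1$ norm. It is also homogeneous of degree one in the density and $\lambda$ jointly. For $\Psi^\pm_\varrho$ this follows from the definitions, and for $I^\pm$ it follows from \eqref{eq:legendre}. Hence
\[
\Theta(g_1,\lambda)\le e^\eta\,\Theta(g_2,\lambda e^{-\eta})+\|(g_1-e^\eta g_2)_+\|_{L^1(\Q)}.
\]
Use this and \eqref{eq:flat}, in both directions, to replace $F_r$ by $g$ in Step 1. Lemma \ref{lem:hex} then replaces $\Psi^\pm_{\e\pm r}$ by $I^\pm$, at a cost $O(k^4e^{-k})$. Finally replace $g$ by $F_\e$ in the same way. The logarithms of the total prefactor and of the total change in $\lambda$ are at most $2\eta+O(e^{-k})$ in absolute value. This is less than $e^{-t/20}$ for small $\e$.
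\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Work on the event of probability one on which Theorem \ref{thm:levels} and Proposition \ref{prop:cover} hold. The function $\omega$ is the distribution function of a random variable $V\ge0$ with exponential tail. Write $\mathbf E$ for expectation over $V$. The substitution $u=e^{-v}$ in \eqref{eq:K} gives
\[
K(\gamma)=\mathbf Ee^{(1-\gamma)V},\qquad\log\kappa=\mathbf EV-1.
\]

\step{Step 1. The critical window.}
We have $I^+(F_\e,\lambda)=\mathbf E\int_\Q F_\e\one\{\log F_\e>\log\lambda+V\}\,dx$. Apply Theorem \ref{thm:levels}(ii) with $\gamma=1$, and expand $\Phi$ to first order around $V=\mathbf EV$. Together with Proposition \ref{prop:cover}, this gives, uniformly in $\lambda$,
\[
\Psi^+_\e(\mu,\lambda)=\mu(\Q)\,\Phi\Big(\frac{t/2+H(1)-\log\lambda-\mathbf EV}{\sqrt t}\Big)+O(1/t).
\]
Set
\[
\lambda_0=\kappa^{-1}\exp\big(t/2+H(1)-a_q\sqrt t\big),\qquad\fm=\mu(\Q)\varphi(a_q)/\sqrt t.
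\]
For each fixed $u>0$ we obtain
\[
\Psi^+_\e(\mu,\lambda_0u)=q\mu(\Q)+\fm\,(-1-\log u+o(1)).
\]
By Lemma \ref{lem:dual} with $\gamma=1$, for each $w>0$,
\[
\mathsf M_\e\Big(\frac{w\fm}{\pi\e^2\lambda_0}\Big)=q\mu(\Q)+\fm\,(\log w+o(1)).
\]
Taking $w$ on either side of $1$ shows that $\mathsf N_\e(q)\sim\fm/(\pi\e^2\lambda_0)$. This is (i).

\step{Step 2. The other exponents.}
If $\gamma>1$, use the sign $+$ and $\phi(v)=e^{(1-\gamma)v}\omega(v)$. If $0<\gamma<1$, use the sign $-$ and $\phi(v)=e^{(1-\gamma)v}(1-\omega(v))$. Since $1-\omega(v)\le Ce^{-v}$, in both cases $\phi$ is integrable and of bounded variation. Moreover
\[
\int\phi=\frac{K(\gamma)}{|\gamma-1|},\qquad I^\pm(F_\e,\lambda)=\lambda^{1-\gamma}\int_\Q F_\e^\gamma\,\phi(\log F_\e-\log\lambda)\,dx.
\]
Set
\[
c_t=\frac{K(\gamma)W(\gamma)}{\sqrt{2\pi t}},\qquad\lambda_0=c_t^{1/\gamma}e^{(\gamma-1/2)t},\qquad\fm=c_t^{1/\gamma}e^{-(\gamma-1)^2t/2}.
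\]
Apply Corollary \ref{cor:local} with $y=O(\log t)$, and Proposition \ref{prop:cover} with $N>(\gamma-1)^2/2$. For each fixed $u>0$,
\[
\Psi^\pm_\e(\mu,\lambda_0u)\sim\fm\,\frac{u^{1-\gamma}}{|\gamma-1|}.
\]
So Lemma \ref{lem:dual} applies with $\psi(u)=u^{1-\gamma}/(\gamma-1)$, where $b=0$ if $\gamma>1$ and $b=\mu(\Q)$ if $\gamma<1$. Since $\fm/\lambda_0=e^{-\gamma^2t/2}$, the number $n_\e$ corresponds to $w=\pi$. We get
\[
\mathsf M_\e(n_\e)=b+\fm\Big(\frac\gamma{\gamma-1}\,\pi^{1-1/\gamma}+o(1)\Big),
\]
which is (ii).
\end{proof}

\section{Typical points and Hausdorff measure}\label{sec:haus}

\begin{proof}[Proof of Theorem \ref{thm:BM}]
Throughout, $x$ is the root.

\step{Step 1. Decoupling at the root.}
By \eqref{eq:mart}, if $\Xi\ge0$ depends only on $x$ and $\cF_{s_k,1}$, then
\begin{equation}\label{eq:root}
\widehat\E\,\Xi=\int_\Q\E[X_k(x)\,\Xi(x)]\,dx.
\end{equation}
In particular $0<X_k(x)<\infty$ almost surely under $\widehat\P$. By the Cauchy--Schwarz inequality, \eqref{eq:osc} and Corollary \ref{cor:reg}, the $\widehat\P$-probabilities that \eqref{eq:incr} fails are summable.

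Let $\varrho=r_k/k$, and let $\mathcal A_k(y)$ be the event that some point of $B(y,\varrho)$ is not $k$-regular. By Fubini's theorem,
\[
\mu\{x\in\Q:x\text{ is not $k$-regular}\}\le\int_{[-1,2]^2}F_\varrho(y)\,\one_{\mathcal A_k(y)}\,dy.
\]
By (F4) and Corollary \ref{cor:reg}, the expectations of the right side are summable. Thus, $\widehat\P$-almost surely, $x$ is $k$-regular for all large $k$, and
\[
R_k:=X_k(x)\exp\Big(-\sum_{j=3}^kY_j(x)\Big)
\]
converges to a limit in $(0,\infty)$. It remains to approximate the partial sums of the $Y_j(x)$.

\step{Step 2. Independence.}
Let $\widetilde\P$ be the product over $j\ge3$ of the tilted laws of $Y_j$ from Lemma \ref{lem:Y}. Let $A$ be a set of sequences that depends only on the coordinates $j\le k$. By \eqref{eq:root}, translation invariance and $\prod_j\E e^{Y_j}<\infty$,
\[
\widehat\P\Big((Y_j(x))_j\in A,\ \sup_nR_n\le M\Big)\le M\,\E\Big[e^{Y_3+\dots+Y_k}\one\{(Y_j)_j\in A\}\Big]\le CM\,\widetilde\P(A).
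\]
This inequality between finite measures extends from cylinder sets to all Borel sets. Letting $M\to\infty$ shows that the law of $(Y_j(x))_j$ under $\widehat\P$ is absolutely continuous with respect to $\widetilde\P$. As $\widetilde\P$ is trivial on the tail $\sigma$-field, the two laws agree there.

Goldstein's theorem \cite{Gol} states that two random sequences whose laws agree on the tail $\sigma$-field can be coupled so that they eventually coincide. So, on an extension, there is a sequence $(\widetilde Y_j)$ with law $\widetilde\P$ such that $\widetilde Y_j=Y_j(x)$ for all large $j$.

\step{Step 3. Gaussian coupling.}
Let $\widetilde v_j=\Var\widetilde Y_j$. Apply \eqref{eq:sak} with $h=4$ independently on each range $2^i<j\le2^{i+1}$. The maximal discrepancy on this range exceeds $2^{-i/8}$ with probability $O(2^{-i/2})$. We obtain independent standard Gaussians $\mathsf g_j$ such that $\sum_j(\widetilde Y_j-\E\widetilde Y_j-\widetilde v_j^{1/2}\mathsf g_j)$ converges almost surely.

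By Lemma \ref{lem:Y}, the series $\sum_j|\E\widetilde Y_j-v_j/2|$ and $\sum_j(\widetilde v_j^{1/2}-v_j^{1/2})^2$ converge. Choose a Brownian motion with $\sB_{t_j}-\sB_{t_{j-1}}=v_j^{1/2}\mathsf g_j$. Then $\sum_{j\le k}Y_j(x)-\sB_{t_k}-t_k/2$ converges almost surely.

Finally, if $\e$ has level $k$, then $|t-t_k|\le C/k$. The oscillation of $\sB$ on these intervals tends to zero almost surely. Together with Step 1, this proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:haus}]
Put $\psi(t)=\log(\sh(\e)/\pi\e^2)-t/2$. By Theorem \ref{thm:BM}, $\widehat\P$-almost surely,
\begin{equation}\label{eq:density}
\log\frac{\mu(B(x,\e))}{\sh(\e)}=\sB_t-\psi(t)+\zeta+o(1),\qquad\frac{\mu(B(x,\e/10))}{\mu(B(x,\e))}\to\frac1{100}.
\end{equation}
The second statement holds because $t(\e/10)-t(\e)=O(e^{-t})$.

\step{Step 1. A zero--infinity law.}
The tail $\sigma$-field of Brownian motion is trivial, so $L=\limsup_{t\to\infty}(\sB_t-\psi(t))$ is almost surely constant. If $L$ were finite, then $\sB_1=L-\limsup(\sB_t-\sB_1-\psi(t))$ would be independent of itself. Hence $L=\pm\infty$. We now use the density arguments of Rogers and Taylor \cite{RT}.

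\step{Step 2. If $L=+\infty$, then {\rm(A)} holds.}
By \eqref{eq:density}, almost surely the set
\[
E=\Big\{x\in\Q:\limsup_{r\to0}\mu(B(x,r/10))/\sh(r)=\infty\Big\}
\]
has full $\mu$-measure in $\Q$. Given $M$ and $\delta\in(0,1)$, choose for each $x\in E$ a radius $r_x<\delta$ with $\mu(B(x,r_x/10))\ge M\sh(r_x)$. By the Vitali covering lemma, there is a disjoint subfamily of these balls whose fivefold enlargements cover $E$. The enlargements have diameters $r_{x_i}$, and $\sum_i\sh(r_{x_i})\le\mu([-1,2]^2)/M$. Hence $\cH^\sh(E)=0$.

\step{Step 3. If $L=-\infty$, then {\rm(B)} holds.}
Let
\[
E_{\eta,\delta}=\{x\in\Q:\mu(B(x,r))\le\eta\,\sh(r)\text{ for all }r\le\delta\}.
\]
Almost surely, for every $\eta>0$, these sets increase to a set of full $\mu$-measure in $\Q$ as $\delta\downarrow0$. A set of diameter $r\le\delta$ that meets $E_{\eta,\delta}$ has mass at most $\eta\,\sh(r)$. So $\mu(A\cap E_{\eta,\delta})\le\eta\,\cH^\sh(A)$ for every Borel set $A\subset\Q$. If $\cH^\sh(A)<\infty$, let $\delta\to0$ and then $\eta\to0$ to get $\mu(A)=0$.

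\step{Step 4. The integral test.}
Statements (A) and (B) exclude each other, since $\mu(\Q)>0$. For the gauges in the theorem, $\psi(t)=\sqrt t\,g(t)-\log\pi$. Kolmogorov's test \cite{IM} states that, for positive nondecreasing $g$, the probability that $\sB_t>\sqrt t\,g(t)$ for arbitrarily large $t$ is one if $\int^\infty t^{-1}g(t)e^{-g(t)^2/2}dt$ diverges, and zero otherwise. This is condition \eqref{eq:test}. By Step 1, $L=+\infty$ in the first case and $L=-\infty$ in the second. If $g\equiv0$, then \eqref{eq:test} holds and $L=+\infty$.
\end{proof}

\appendix

\section{Optimal placement of balls}

For $d>0$, let $\mathsf c(d)$ be the fraction of a regular hexagon of area $\pi/d$ that is covered by the concentric unit disc, and let $\mathsf c(0)=0$. Then $\mathsf c(d)=d$ for $d\le\pi/\sqrt{12}$ and $\mathsf c(d)=1$ for $d\ge2\pi/\sqrt{27}$. In between, the hexagon has inradius $\cos\theta$ for some $\theta\in[0,\pi/6]$. Removing six circular segments from the disc gives
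\[
d=\frac\pi{\sqrt{12}\cos^2\theta},\qquad\mathsf c(d)=d\Big(1-\frac{6\theta}\pi\Big)+\sqrt3\tan\theta,\qquad\mathsf c'(d)=1-\frac{6\theta}\pi.
\]
So $\mathsf c$ is concave. For $g\ge0$ and $\lambda>0$ it follows that
\begin{equation}\label{eq:legendre}
\begin{aligned}
g\,\omega(\log(g/\lambda))&=\max_{d\ge0}\{g\,\mathsf c(d)-\lambda d\},\\
g\,(1-\omega(\log(g/\lambda)))&=\min_{d\ge0}\{g\,(1-\mathsf c(d))+\lambda d\}.
\end{aligned}
\end{equation}
The optimum is at $d=0$ if $g\le\lambda$, and at $1-6\theta/\pi=\lambda/g$ otherwise.

Fejes T\'oth's theorem on sums of moments \cite{FT,Gru} states the following. Let $S$ be a convex polygon with at most six sides, let $x_1,\dots,x_n$ be points in the plane, and let $\phi$ be nondecreasing. Then
\[
\int_S\min_i\phi(|x-x_i|)\,dx\ge n\int_{S_n}\phi(|x|)\,dx,
\]
where $S_n$ is a regular hexagon of area $|S|/n$ centered at the origin. Taking $\phi=\one_{(r,\infty)}$ shows that $n$ balls of radius $r$ cover an area at most $|S|\,\mathsf c(n\pi r^2/|S|)$ of $S$.

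\begin{lemma}\label{lem:hex}
Let $g\ge0$ be constant on each square of a partition of $\Q$ into squares of side $R$. Then
\[
|\Psi^\pm_r(g,\lambda)-I^\pm(g,\lambda)|\le\frac{12r}R\int_\Q g\,dx.
\]
\end{lemma}

\begin{proof}
It suffices to treat the sign $+$. Given a collection of balls, assign each ball to the square that contains its center, if there is one. If $n_S$ balls are assigned to $S$, they cover an area at most $|S|\,\mathsf c(n_S\pi r^2/|S|)$ of $S$. The other balls cover an area at most $4Rr$ of $S$. Summing over $S$ and using \eqref{eq:legendre} gives $\Psi^+_r\le I^++(4r/R)\int_\Q g$.

Conversely, in each square $S$ on which $g>\lambda$, let $d$ be the optimizer in \eqref{eq:legendre}. Tile the plane by regular hexagons of area $\pi r^2/d$. Their diameter is less than $3r$, so those contained in $S$ cover all of $S$ except an area at most $12Rr$. Put a ball at the center of each of them. Each contributes at least its hexagon's area times $g\,\mathsf c(d)-\lambda d$, a number in $[0,g]$. Hence $\Psi^+_r\ge I^+-(12r/R)\int_\Q g$.
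\end{proof}

\section{Convex duality}

\begin{lemma}\label{lem:dual}
Let $\gamma>0$, and let $\psi:(0,\infty)\to\R$ satisfy $\psi'(u)=-u^{-\gamma}$. Let $\lambda_0>0$, $\fm>0$ and $b$ depend on $\e$. Suppose that for every fixed $u>0$,
\[
\Psi^+_\e(\mu,\lambda_0u)=b+\fm\,(\psi(u)+o(1)).
\]
Then for every fixed $w>0$, with $u=w^{-1/\gamma}$,
\[
\mathsf M_\e\Big(\frac{w\fm}{\pi\e^2\lambda_0}\Big)=b+\fm\,(\psi(u)+uw+o(1)).
\]
\end{lemma}

\begin{proof}
The upper bound follows from the definition of $\Psi^+_\e(\mu,\lambda_0u)$. For the lower bound, fix $u_1>u$. Choose $\cC$ that attains $\Psi^+_\e(\mu,\lambda_0u_1)$ up to $o(\fm)$, and put $w_\e=\pi\e^2\lambda_0|\cC|/\fm$. Using $\cC$ as a competitor at $\lambda_0u_2$ gives, for every fixed $u_2>0$,
\[
\psi(u_2)\ge\psi(u_1)-(u_2-u_1)w_\e-o(1).
\]
Taking $u_2$ close to $u_1$ on either side shows that $w_\e\to u_1^{-\gamma}<w$. So for small $\e$ the collection $\cC$ has at most $w\fm/(\pi\e^2\lambda_0)$ balls. It captures mass $b+\fm(\psi(u_1)+u_1^{1-\gamma}+o(1))$. Now let $u_1\downarrow u$.
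\end{proof}

\end{document}
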